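\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Coex}{\mathrm{Coex}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Speed decides coexistence for competing germ-grain models with unbounded radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two infections which compete for $\R^d$, $d\ge2$. Each one spreads by spherical outbursts, generated by a Poisson point process in the region it already holds, and each one has its own rate and its own law of radii. We only require a finite moment of some order larger than $d+1$. Our main result states that the two types almost surely do not both grow without bound if their asymptotic speeds, when they grow alone, are different. For a common law of radii, this settles in every dimension the coexistence conjecture for the model of Deijfen, H\"aggstr\"om and Bagley, which was known only outside an unidentified countable set of rates. No stochastic ordering between the types is assumed. We also prove the converse: two types with the same speed coexist with positive probability, however different their outbursts are. For instance, with rates $\lambda_i$ and deterministic radii $R_i$, coexistence is possible if and only if $\lambda_1R_1^{d+1}=\lambda_2R_2^{d+1}$.
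\end{abstract}

\section{Introduction}

Consider two infections started from two disjoint balls of $\R^d$, $d\ge2$. The region held by type $i$ produces outbursts at rate $\lambda_i$ per unit of volume. An outburst is a ball with a random radius, and it gives the type of its centre to those of its points which are still healthy. This model is due to Deijfen, H\"aggstr\"om and Bagley \cite{DHB}, and its one-type version to Deijfen \cite{D}. Coexistence means that both types invade unbounded regions. When the two types share the same law of radii, it is conjectured that coexistence has positive probability if and only if $\lambda_1=\lambda_2$; see \cite{DHB,CR}. Coexistence for equal rates was established in \cite{DH}. The converse was obtained in \cite{DHB} for all but countably many values of $\lambda_2/\lambda_1$, and so for no given value. Our theorems imply the conjecture in every dimension, as soon as the radii have a moment of some order larger than $d+1$. This assumption covers almost the whole regime of linear growth, for which a moment of order $d+1$ is necessary \cite{GoM}.

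The question comes from the two-type Richardson model on $\mathbf{Z}^d$ of H\"aggstr\"om and Pemantle \cite{HP1}. There, coexistence for equal rates was proved in \cite{HP1,GM1,H}, and its absence outside a countable set of rates in \cite{HP2}. Garet and Marchand \cite{GM2} extended the latter result to stochastically ordered families of passage times. The exceptional set was removed in the half-plane by Ahlberg, Deijfen and Hoffman \cite{ADH}, and very recently on $\mathbf{Z}^2$ by Amir, Elboim and Kozma \cite{AEK}.

In all these statements the two types are either identical or stochastically ordered. In a general setting they are neither: one type may use rare and large outbursts while the other uses frequent and small ones. Each type $i$ still has an asymptotic speed $v_i$ when it grows alone, and one expects coexistence to be possible exactly when the speeds agree. This is how the conjectures are phrased in the introduction of \cite{GM2}. We prove both halves of this statement for the continuum model (Theorems \ref{th:coex} and \ref{th:main}). The lack of order is a real difficulty. For ordered types, a fast point can always do the work of a slow one, so the infected region contains the free growth of the slow type. Without order, each type is an obstacle for the other, and a mixed front could a priori be slower than both pure fronts.

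Our strategy for the absence of coexistence is taken from the work of Coupier, Dereudre and Le Stum on stopped germ-grain models \cite{CDS}; see also \cite{CDS0,CDG}. They rule out an infinite branch by means of \emph{almost looping points}, where a bounded modification of the Poisson process closes a loop. On the one hand, an infinite branch has only finitely many such points. On the other hand, the grains with exceptionally long range \emph{pollute} only a sparse region, and outside this region \emph{shields} force almost looping points to appear. Here the infinite branch is the surviving fast type, and the loop is a shell that it closes around the slow type. Our model is not stationary, so L\'evy's zero-one law replaces the mass transport principle. The main new point is the shield. By a multiscale selection, we find a non-polluted point at which the fast type sets a record. A whole space-time cone with apex at this point is then free of fast points. Inside the cone the slow type meets no obstacle, and this forces it to stay out of a slightly smaller cone, since otherwise it would have reached the apex first. We use isotropy in an essential way, and we make no claim about lattice models.

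Section \ref{s:model} describes the model and two examples, and Section \ref{s:results} contains the results. In Section \ref{s:free} we control the growth of a single type and the polluted region. The two theorems are proved in Sections \ref{s:coex} and \ref{s:main}.

\section{The competing germ-grain model}
\label{s:model}

\subsection{The two-type dynamic}

Let $d\ge2$. We write $B(z,r)$ for the open Euclidean ball, which is empty if $r\le0$. Space-time $\R^d\times\R$ carries the norm $\|(z,s)\|:=|z|+|s|$, whose open balls are denoted by $Q(p,r)$. Let $\nu_1,\nu_2$ be non-zero finite measures on $(0,\infty)$ such that
\begin{equation}
\label{eq:moment}
\exists\chi>d+1,\qquad \int R^{\chi}\,\nu_i(dR)<\infty\quad\text{for }i=1,2.
\end{equation}
This is assumed throughout. We fix $0<b<b'$ with $\nu_i([b,b'])>0$ for $i=1,2$.

Let $\X^1,\X^2$ be independent Poisson point processes on $\R^d\times\R\times(0,\infty)$ with intensities $\Leb\otimes\Leb\otimes\nu_i$. A point $(c,s,R)$ is called an \textbf{outburst}. Its \textbf{germ} is $c$, its \textbf{grain} is $B(c,R)$, and it is \textbf{located} at $(c,s)$. Outbursts with negative times play no role in the dynamic and only serve to make the estimates translation invariant.

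\begin{defin}
Let $S^1_0,S^2_0$ be disjoint, non-empty, bounded Borel sets. An outburst $(c,s,R)\in\X^i$ with $s>0$ is \textbf{effective} if $c\in S^i_{s-}$. In this case
$$S^i_s:=S^i_{s-}\cup\big(B(c,R)\setminus S^{3-i}_{s-}\big).$$
The sets do not change otherwise. We denote by $\Coex$ the event that $\bigcup_tS^1_t$ and $\bigcup_tS^2_t$ are both unbounded.
\end{defin}

Since $\int R^d\nu_i(dR)<\infty$, the expected infected volume grows at most exponentially. So there are finitely many effective outbursts in bounded time, and $(S^1_t,S^2_t)$ is a well-defined Markov jump process. We shall often restart it at a stopping time and translate it in space.

\subsection{Examples}

\subsubsection{Common law of radii (Model 1)}
Take $\nu_i=\lambda_iF$, where $F$ is a probability measure. This is the model of \cite{DHB}.

\subsubsection{Two deterministic radii (Model 2)}
Take $\nu_i=\lambda_i\delta_{R_i}$. If $\lambda_1<\lambda_2$ and $R_1>R_2$, the outbursts of neither type dominate those of the other.

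\subsection{Chains and lineages}

A \textbf{chain} of $\X^i$ is a finite sequence $(c_j,s_j,R_j)_{1\le j\le n}$ of its outbursts with $s_1<\dots<s_n$ and $c_{j+1}\in B(c_j,R_j)$. It \textbf{covers} the points of its last grain. The \textbf{free growth} $G^i(A;s,t)$ is the union of $A$ and of the grains of all chains of $\X^i$ with $c_1\in A$ and times in $(s,t]$. It is the region that type $i$ would infect if it were alone.

Two facts link chains to the competition. The first one follows by induction along the chain:
\begin{equation}
\label{eq:effective}
\begin{array}{c}
\text{if $c_1$ is infected before time $s_1$ and $c_j\notin S^{3-i}_{s_j}$ for all $j$,}\\
\text{then all the outbursts of the chain are effective.}
\end{array}
\end{equation}
Conversely, let $z\in S^i_t$. Going back to the outburst which infected $z$, then to the one which infected its germ, and so on, we get an effective chain which starts in $S^i_0$ and covers $z$. This is the \textbf{lineage} of $z$. It is empty if $z\in S_0^i$. For $0\le s\le t$, the \textbf{ancestor} of $z$ at time $s$ is the first germ of the lineage with time larger than $s$, or $z$ itself if there is none. It belongs to $S^i_s$.

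\section{Results}
\label{s:results}

\subsection{The speed of a single type}

Gou\'er\'e and Marchand \cite{GoM} proved that the free growth is linear when
$$\int_0^\infty\Big(\int_{[x,\infty)}R\,\nu_i(dR)\Big)^{1/d}dx<\infty.$$
That is, for some $C<\infty$, a.s.\ $G^i(B(0,1);0,T)\subset B(0,CT)$ for all large $T$. Their condition follows from \eqref{eq:moment}, and this is the only result on the model that we import. We need the shape theorem with a polynomial rate.

\begin{prop}
\label{pr:rate}
There exist $v_1,v_2\in(0,\infty)$ and $\beta>0$ such that, for $i=1,2$ and all large $r$, with probability at least $1-r^{-\beta}$,
$$\forall T\in[0,r],\qquad B(0,v_iT-r^{1-\beta})\subset G^i(B(0,1);0,T)\subset B(0,v_iT+r^{1-\beta}).$$
\end{prop}

The number $v_i$ depends only on $\nu_i$ and $d$. It is the \textbf{speed} of type $i$.

\subsection{Coexistence and absence of coexistence}

Some assumption on the initial sets is needed for coexistence, because one type could be enclosed from the start.

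\begin{theo}
\label{th:coex}
Assume that $v_1=v_2$, and that $S^1_0$ and $S^2_0$ are open and lie on opposite sides of a hyperplane. Then $\PP(\Coex)>0$. Moreover, with positive probability, each type infects all but a bounded part of an open cone.
\end{theo}

\begin{theo}
\label{th:main}
Assume that $v_1\ne v_2$, and that $S^1_0$ and $S^2_0$ are open. Then $\PP(\Coex)=0$.
\end{theo}

\begin{coro}
Start from two disjoint open balls. In Model 1, $\PP(\Coex)>0$ if and only if $\lambda_1=\lambda_2$. In Model 2, $\PP(\Coex)>0$ if and only if $\lambda_1R_1^{d+1}=\lambda_2R_2^{d+1}$.
\end{coro}

\begin{proof}
Multiplying $\nu_i$ by $\lambda$ multiplies the speed by $\lambda$. The growth driven by $\lambda\delta_R$ is obtained from the one driven by $\delta_1$ by multiplying lengths by $R$ and times by $(\lambda R^d)^{-1}$. So its speed is proportional to $\lambda R^{d+1}$.
\end{proof}

\section{Free growth and pollution}
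\label{s:free}

The letters $C,c_*$ denote positive constants which may change from line to line. Unless otherwise stated, they depend only on $d,\nu_1,\nu_2$.

\subsection{Proof of Proposition \ref{pr:rate}}

We consider one type and drop the index $i$. Let us start with crude bounds. The third one deals with very small radii.

\begin{lem}
\label{lem:crude}
There is $C$ such that the following holds for each $A\ge1$ and all large $r$. Let $a:=r^{-1/(4d)}$ and $\ell\in[r^{3/4},4r]$. Let $\Lambda$ be $\R^d$ or $\overline B(0,r)$. In $(i)$ and $(ii)$, keep only the outbursts with germ in $\Lambda$ and radius in $[b,b']$.
\begin{itemize}
\item[$(i)$] For $z\in\Lambda$, the mean time needed to infect $B(z,\ell)\cap\Lambda$ from $B(z,a)$ is at most $C\ell$.
\item[$(ii)$] With probability at least $1-e^{-r^{1/4}}$, we have $B(z,\ell)\cap\Lambda\subset G(B(z,a);s,s+C\ell)$ for all $(z,s)\in Q(0,Ar)$ with $z\in\Lambda$.
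\item[$(iii)$] With probability at least $1-e^{-r}$, every chain located in $Q(0,Ar)$ whose radii are all smaller than $a$ has fewer than $r$ outbursts.
\end{itemize}
\end{lem}

\begin{proof}
Join $z$ to $y\in B(z,2\ell)\cap\Lambda$ by points $z=z_0,\dots,z_n=y$ of $\Lambda$, with steps at most $b/4$ and $n\le C\ell$. An outburst with germ in $B(z_j,b/4)$ and radius at least $b$ covers $B(z_{j+1},b/4)$. So the time needed to infect $B(y,b/4)$ from $B(z,a/2)$ is dominated by a sum of independent exponential variables, one with rate $c_*a^d=c_*r^{-1/4}$ and at most $C\ell$ with rate $c_*$. It exceeds $T$ with probability at most $\exp(-c_*r^{-1/4}T)$ when $T\ge C\ell$. A union bound over $C\ell^d$ targets $y$ gives $(i)$. A further union bound over integer times and an $a/2$-net of centres gives $(ii)$.

For $(iii)$, the expected number of such chains with $n=\lceil r\rceil$ outbursts is at most $C(Ar)^{d+1}(CAra^d)^{n-1}/(n-1)!$ by the Mecke formula. This is less than $e^{-r}$ for large $r$, because $a\to0$.
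\end{proof}

The proof of Proposition \ref{pr:rate} combines a variance bound of Aldous \cite{A} with the use of isotropy made by Howard and Newman \cite{HN}. By \eqref{eq:moment}, we can fix $\theta\in(0,\frac1{4d}]$ such that $(1-\theta)\chi\ge d+1+\theta$. Put
$$\ell:=r^{1-\theta},\qquad\theta':=\theta/(12d),\qquad \ell':=r^{1-\theta'},\qquad\Lambda:=\overline B(0,r).$$

\medskip\noindent\textbf{Concentration.} Consider the growth from $B(0,1)$ which uses only the outbursts with germ in $\Lambda$ and radius at most $\ell$. For $y\in\Lambda$, let $\tau_y$ be the time at which it infects $y$. Let $H(S)$ be the mean of this time when the growth starts from $S$. The function $H$ is non-increasing and depends only on $S\cap\Lambda$. By Lemma \ref{lem:crude}, $H(B(0,1))\le Cr$, and $\sup_y\tau_y\le C_1r$ for a constant $C_1$, outside an event of probability $e^{-r^{1/4}}$.

Say that $S$ is \emph{fat} if each of its points is within distance $2\ell$ of some $z\in\Lambda$ with $B(z,a)\subset S$. On the event of Lemma \ref{lem:crude} $(iii)$, the infected set is fat until time $C_1r$. Indeed, one goes back along the lineage to the last grain with radius at least $a$, or to $B(0,1)$, and uses $ra\le\ell$. If $S$ is fat and $S'$ is obtained from $S$ by one outburst, then $S'\cap\Lambda$ is infected from $S$ in mean time at most $C\ell$, by Lemma \ref{lem:crude} $(i)$. Hence $0\le H(S)-H(S')\le C\ell$.

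The conditional expectation of $\tau_y$ at time $t$ is $t\wedge\tau_y$ plus the value of $H$ at the current set. Stop this martingale at the first time the set is not fat. It has finite variation. Its jumps have size at most $C\ell$, and their sizes add up to at most $Cr$. So its quadratic variation is at most $C\ell r$, and Chebyshev's inequality gives
\begin{equation}
\label{eq:conc}
\PP\big(|\tau_y-\EE\tau_y|>r^{1-\theta/3}\big)\le Cr^{-\theta/3}.
\end{equation}
By fatness and Lemma \ref{lem:crude} $(ii)$, outside an event of probability $Ce^{-r^{1/4}}$ we have $|\tau_y-\tau_{y'}|\le C\ell'$ whenever $|y-y'|\le\ell'$. By \eqref{eq:conc}, the means satisfy the same bound. We apply \eqref{eq:conc} on an $\ell'$-net of $\Lambda$, which has $Cr^{\theta/12}$ points. With probability at least $1-Cr^{-\theta/4}$, we get $|\tau_y-\EE\tau_y|\le C\ell'$ for all $y\in\Lambda$. Note that $\EE\tau_y$ depends only on $|y|$.

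Let us come back to the full growth from $B(0,1)$. Let $\sigma(\rho)$ be the time at which it meets the sphere of radius $\rho$, and $\tau(\rho)\ge\sigma(\rho)$ the time at which it contains $\overline B(0,\rho)$. The infected set is connected, so $\sigma$ is non-decreasing, and so is its smallest median $M(\rho)$. By the choice of $\theta$, with probability at least $1-Cr^{-\theta}$ no outburst located in $\Lambda\times[0,C_1r]$ has radius larger than $\ell$. The two growths then agree until time $\sigma(r)\wedge C_1r$, and the full one is always larger. Consequently, with probability at least $1-Cr^{-\theta/4}$,
\begin{equation}
\label{eq:median}
\forall\rho\le r,\qquad M(\rho)-C\ell'\le\sigma(\rho)\le\tau(\rho)\le M(\rho)+C\ell'.
\end{equation}

\medskip\noindent\textbf{Near additivity.} Let $\rho+\rho'\le r$. We claim that
\begin{equation}
\label{eq:add}
|M(\rho+\rho')-M(\rho)-M(\rho')|\le C\ell'.
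\end{equation}
Let $e$ be a unit vector. With high probability, $B(\rho e,1)$ is infected at time $M(\rho)+C\ell'$, and the growth from this ball reaches $(\rho+\rho')e$ within a further time $M(\rho')+C\ell'$. This gives the upper bound on $M(\rho+\rho')$.

For the lower bound, by monotonicity we may assume that $M(\rho)$ and $M(\rho')$ exceed a large multiple of $\ell'$. At time $s:=M(\rho)-C\ell'$, with high probability the infected set lies in $B(0,\rho)$. Cover this ball by $Cr^{\theta/12}$ balls $B(z,\ell')$ with $|z|\le\rho$. By Lemma \ref{lem:crude} $(ii)$, each of them is contained in $G(B(z,1);s-C\ell',s)$. Apply \eqref{eq:median} to each of these growths. With high probability, none of them leaves $B(z,\rho')$ before time $s+M(\rho')-C\ell'$. This proves \eqref{eq:add}.

It follows that $\mu(\rho):=\lim_n2^{-n}M(2^n\rho)$ exists, and that $|M(\rho)-\mu(\rho)|\le C(1+\rho)^{1-\theta'}$. The function $\mu$ is additive and non-decreasing, hence linear. It is not zero, by \eqref{eq:median} and the theorem of \cite{GoM}. Write $\mu(\rho)=\rho/v$. Proposition \ref{pr:rate} now follows from \eqref{eq:median}, applied with $(v+1)r$ in place of $r$, for any $\beta<\theta'$. \qed

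\subsection{Regular sets}

Fix $\alpha>0$ with $(3d+4)\alpha<\min(\beta,\frac1{4d})$.

\begin{defin}
Let $\ell:=r^{1-\alpha}$ and $a:=r^{-1/(4d)}$. A space-time set $Q$ is \textbf{regular at scale $r$} if the following holds for $i=1,2$.
\begin{itemize}
\item[\rm(R1)] The last grain of any chain of $\X^i$ located in $Q$ is contained in $B(c_1,v_i(s_n-s_1)+\ell)$. In particular, all radii are at most $\ell$.
\item[\rm(R2)] If the segment from $(z,s)$ to $(y,s+|y-z|/v_i)$ lies in $Q$, some chain of $\X^i$ with $c_1\in B(z,a)$ and $s_1>s$ covers $y$ and is located within distance $\ell$ of this segment.
\item[\rm(R3)] If a chain of $\X^i$ located in $Q$ has all its radii smaller than $a$, its grains lie in $B(c_1,\ell)$.
\end{itemize}
\end{defin}

This property passes to subsets. It depends only on the outbursts located within distance $r$ of $Q$.

\begin{lem}
\label{lem:regular}
For large $r$, the set $Q(0,4r)$ is regular at scale $r$ with probability at least $1-r^{-\alpha}$.
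\end{lem}

\begin{proof}
Let $A$ be a large constant and $\ell_1:=r^{1-3\alpha}$. Apply Proposition \ref{pr:rate}, with $2Ar$ in place of $r$, at each point of an $\ell_1$-net of $Q(0,2Ar)$. The total probability of failure is at most $Cr^{3\alpha(d+1)-\beta}=o(r^{-\alpha})$. By Lemma \ref{lem:crude} $(ii)$, the growth from $B(z,a)$ at time $s$ is contained in the growth from a unit ball at an earlier net point, and contains the growth from a unit ball at a later one, both points being within distance $C\ell_1$ of $(z,s)$. Hence, for all $(z,s)\in Q(0,Ar)$ and $T\le Ar$,
$$B(z,v_iT-C\ell_1)\subset G^i(B(z,a);s,s+T)\subset B(z,v_iT+C\ell_1).$$
The second inclusion gives (R1). In the setting of (R2), the first one gives a chain which covers $y$ by time $s+|y-z|/v_i+C\ell_1$. By the second one, its outbursts satisfy
$$|c_j-z|\le v_i(s_j-s)+C\ell_1,\qquad |y-c_j|\le|y-z|-v_i(s_j-s)+C\ell_1.$$
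In Euclidean space, this places $(c_j,s_j)$ within distance $C\sqrt{r\ell_1}\le\ell$ of the segment. Finally, (R3) follows from Lemma \ref{lem:crude} $(iii)$.
\end{proof}

\subsection{The polluted region}
\label{s:pollution}

Under \eqref{eq:moment}, large grains destroy regularity somewhere at every scale. We therefore use a multiscale version of the pollution of \cite{CDS}, with a recursion of the kind used in \cite{Go2}. Put
$$\gamma:=\frac\alpha2,\qquad \kappa:=\frac{\alpha}{4(d+1)},\qquad r_{k+1}:=r_k^{1+\kappa},$$
where $r_0$ is large. The constants $C$ do not depend on $r_0$. Then choose $0<a_0\le\min(\frac14,\frac b8)$ so small that, with probability at least $1-r_0^{-\alpha}$, no outburst located in $Q(0,4r_0)$ has radius smaller than $a_0$.

\begin{defin}
A space-time point $p$ is \textbf{$k$-polluted} in each of the following cases:
\begin{itemize}
\item $Q(p,3r_k)$ is not regular at scale $r_k$;
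\item $k=0$, and an outburst with radius smaller than $a_0$ is located in $Q(p,3r_0)$;
\item $k\ge1$, and $Q(p,r_k)$ contains two $(k-1)$-polluted points at distance at least $12r_{k-1}$.
\end{itemize}
The origin is \textbf{$m$-clean} if, for every $k\ge m$, no point of $Q(0,r_{k+2})$ is $k$-polluted.
\end{defin}

\begin{lem}
\label{lem:clean}
The probability that the origin is $m$-clean tends to $1$ as $m\to\infty$.
\end{lem}

\begin{proof}
Let $\pi_k$ be the probability that $Q(0,r_k)$ contains a $k$-polluted point. By induction, this event depends only on the outbursts located in $Q(0,5r_k)$. Cover $Q(0,2r_k)$ by $Cr_{k-1}^{\kappa(d+1)}$ balls of radius $r_{k-1}$. Independence gives
$$\pi_k\le r_k^{-\alpha}+Cr_{k-1}^{\alpha/2}\pi_{k-1}^2.$$
Since $\pi_0\le2r_0^{-\alpha}$ and $r_0$ is large, we get $\pi_k\le2r_k^{-\alpha}$ for all $k$. The origin thus fails to be $m$-clean with probability at most $C\sum_{k\ge m}r_k^{3\kappa(d+1)-\alpha}=C\sum_{k\ge m}r_k^{-\alpha/4}$.
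\end{proof}

For $D\ge r_0$, let $r(D)$ be the smallest $r_k\ge D$. For $L\ge r_0$, a point $p$ is \textbf{$L$-regular} if $Q(p,D)$ is regular at scale $r(D)$ for all $D\ge L$. Properties (R1)--(R3) then hold in $Q(p,D)$ with
$$\ell=D^{1-\gamma}\qquad\text{and}\qquad a=a(D):=r(D)^{-1/(4d)}.$$
The function $a(\cdot)$ is non-increasing and tends to $0$. If the origin is $m$-clean, it is $r_m$-regular. In particular, it is a.s.\ $L$-regular for some random $L$.

\begin{lem}
\label{lem:disp}
Let $(x_0,t_0)$ be $L$-regular. Consider a chain of $\X^i$ with times in $[s,t]$. Let $z$ be its first germ and let $z'$ be in the closure of its last grain. Then
$$|z'-z|\le v_i(t-s)+CD^{1-\gamma},\qquad D:=L+|s-t_0|+|t-t_0|+\min(|z-x_0|,|z'-x_0|).$$
\end{lem}

\begin{proof}
Let $D'$ be the maximum of $L$ and of twice the largest distance from $(x_0,t_0)$ to a location of the chain. Apply (R1) in $Q((x_0,t_0),D')$ to the chain and its subchains. All the germs and $z'$ are within distance $v_i(t-s)+D'^{1-\gamma}$ of each other. Hence $D'\le CD+2D'^{1-\gamma}$. Since $D'\ge r_0$ is large, $D'\le CD$.
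\end{proof}

\section{Proof of Theorem \ref{th:coex}}
\label{s:coex}

\subsection{Sketch of the proof}

By a change of time, assume that $v_1=v_2=1$. We first send the two types far away in opposite directions. A point which is clearly closer to one type is then infected by that type, as in the description of territories given in \cite{Go1} for identical types. By the curvature of balls, a type which holds a sector at scale $T$ loses only a polynomially small angle when passing to scale $2T$. These losses are summable.

\subsection{A good starting configuration}

After a translation, $S^1_0\subset\{\sca ze>0\}$ and $S^2_0\subset\{\sca ze<0\}$ for a unit vector $e$. We claim that for large $N$, with positive probability, the configuration at time $1$ satisfies
\begin{equation}
\label{eq:start}
\begin{array}{c}
S^1\cup S^2\subset B(0,2N),\quad S^2\subset\{\sca ze\le N/2\},\quad S^1\subset\{\sca ze\ge-N/2\},\\[2pt]
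B(x_i,b/2)\subset S^i\ \text{ for some $x_1,x_2$ with }\ |x_1-Ne|,\ |x_2+Ne|\le N/10.
\end{array}
\end{equation}
Pick $b_i\in[b,b']$ in the support of $\nu_i$. By symmetry, assume $b_2\le b_1$. Pick $z_i$ and $\delta<b/100$ with $B(z_i,10\delta)\subset S_0^i$. We ask for a chain of $\X^2$, followed in time by a chain of $\X^1$. Their radii are within $\delta$ of $b_2$ and $b_1$ respectively. Their germs are within $\delta$ of the points
$$z_2-j(b_2-4\delta)e\qquad\text{and}\qquad z_1+j(b_1-4\delta)e,\qquad j=0,1,\dots,$$
until the distance $N$ has been travelled. We also ask that no other outburst be located in $B(0,2N)\times(0,1]$. This event has positive probability. The germs of the first chain stay in $\{\sca ze<0\}$, and its grains stay in $\{\sca ze<b_2\}$. The germs of the second chain, except the first one, lie in $\{\sca ze>b_1\}$. So both chains are effective by \eqref{eq:effective}, and \eqref{eq:start} holds.

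\subsection{Each type keeps a cone}

Restart the process from \eqref{eq:start}, and assume that the origin is $N$-regular. This has positive probability for large $N$. Let $T\ge N$ and $s,|z|,|y|\le4T$. For a suitable constant $C_2$,
\begin{equation}
\label{eq:voronoi}
\begin{array}{c}
\text{if }B(z,b/2)\subset S^1_s\ \text{ and }\ \mathrm{dist}(y,S^2_s)\ge|y-z|+C_2T^{1-\gamma},\\[2pt]
\text{then $y$ has type 1 by time }s+|y-z|+C_2T^{1-\gamma}.
\end{array}
\end{equation}
Indeed, (R2) gives a chain of $\X^1$ from $B(z,b/2)$ which covers $y$ and satisfies $|y-c_j|+s_j-s\le|y-z|+CT^{1-\gamma}$ for all $j$. If some $c_j$ had type 2 at time $s_j$, or if $y$ had type 2 at time $s_n$, Lemma \ref{lem:disp} would give $\mathrm{dist}(y,S^2_s)\le|y-z|+CT^{1-\gamma}$. We conclude by \eqref{eq:effective}.

Set $T_j:=2^jN^{1+\gamma/2}$, $E_j:=T_j^{1-\gamma/4}$ and $\delta_j:=T_j^{-\gamma/10}$. Set also $\theta_0:=1/10$ and $\theta_{j+1}:=\theta_j-\delta_j$. For large $N$, all the $\theta_j$ exceed $1/20$. Moreover, as $N\to\infty$ and uniformly in $j$,
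$$T_0^{1-\gamma}=o(N),\qquad N+T_j^{1-\gamma}=o(E_j),\qquad E_j=o(\delta_j^2T_j).$$
We prove the following statement by induction on $j$:
\begin{quote}
every $y$ with $T_j/2\le|y|\le2T_j$ and $\big|y/|y|-e\big|\le\theta_j$ has type 1 by time $|y|+E_j$.
\end{quote}
For $j=0$, \eqref{eq:start} gives $\mathrm{dist}(y,S^2_0)\ge|y|-0.7N$ and $|y-x_1|\le|y|-0.8N$, so \eqref{eq:voronoi} applies.

To pass from $j$ to $j+1$, we only have to treat $y=|y|n$ with $2T_j<|y|\le4T_j$ and $|n-e|\le\theta_{j+1}$. Take $s:=T_j$ and $z:=(s-E_j-b)n$. By induction, $B(z,b/2)\subset S^1_s$. Let $z'\in S^2_s$. Lemma \ref{lem:disp} gives $|z'|\le s+E_j$. If $|z'|<s/2$, then $|y-z'|\ge|y|-s/2$. Otherwise the induction hypothesis forces $\big|z'/|z'|-n\big|\ge\delta_j$, and so
$$|y-z'|\ge|y|-|z'|+\tfrac12|z'|\delta_j^2\ge|y|-s-E_j+\tfrac14T_j\delta_j^2.$$
Thus \eqref{eq:voronoi} applies, and $y$ has type 1 by time $|y|+E_j+b+C_2T_j^{1-\gamma}\le|y|+E_{j+1}$.

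On the same event, the same argument applies to type 2 in the direction $-e$. This proves Theorem \ref{th:coex}. \qed

\section{Proof of Theorem \ref{th:main}}
\label{s:main}

We may assume that $v_1=1$ and $v:=v_2>1$. Type 1 is called \emph{slow} and type 2 \emph{fast}. Fix $\eta\in(0,\frac16]$ and $\eps$ such that
\begin{equation}
\label{eq:eta}
\frac{1+3\eta}{v}\le1-4\eta,\qquad \eps:=10^{-5}\eta^3.
\end{equation}
In Section \ref{s:pollution}, we take $r_0$ so large that the numbers $\delta_k:=100\,r_{k-1}/r_k$ satisfy $\sum_{k\ge1}\delta_k\le\eps$.

\subsection{Sketch of the proof}

A type which gets a linear lead closes a shell around the other one (Step 1). A time is \emph{almost looping} if the fast type is about to enter a wide cone free of slow points. A bounded modification of the Poisson processes then gives it a linear lead. Hence coexistence allows only finitely many almost looping integer times (Step 2).

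Steps 3 and 4 are deterministic. They show that an almost looping time occurs whenever the fast type travels a long distance into healthy territory at speed close to $1$, in a clean environment. Step 3 selects a non-polluted record of the fast type, and Step 4 proves that this record is shielded from the slow type.

In the conclusion, we push forward whichever type holds the farthest infected point. If it is the fast type, it wins. If it is the slow type, the fast one has to catch up in order to survive, and this produces a new almost looping time.

\subsection{A linear lead is enough (Step 1)}

An \emph{outward route} is a polygonal line $y_0,\dots,y_n$, with $y_0=0$ or $|y_0|\ge L$, of the following kind. With $D_m:=\max(L,|y_m|)$, the vector $y_{m+1}-y_m$ has length $D_m$, or at most $D_m$ for the last piece. If $y_m\neq0$, it makes an angle at most $\pi/3$ with $y_m$.

\begin{lem}
\label{lem:route}
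Assume that the origin is $L$-regular. Travel along an outward route at speed $v_i$ from time $s\ge0$. Suppose that, in space-time, the piece starting from $y_m$ lies in $Q(0,AD_m)$ for all $m$, and that $D_0$ is large in terms of $A$. Then some chain of $\X^i$ with $c_1\in B(y_0,a(2AD_0))$ and $s_1>s$ covers $y_n$. Each of its outbursts is located within distance $C_A(L+|y|)^{1-\gamma}$ of some point $(y,t)$ of the route.
\end{lem}

\begin{proof}
Let $t_m$ be the time at which the route visits $y_m$, delayed by $C_A\sum_{j<m}D_j^{1-\gamma}$. The $D_j$ grow geometrically from $j=1$ on, so the delay is $O(D_m^{1-\gamma})$. Use (R2) in $Q(0,2AD_m)$. Every point of $B(y_{m+1},1)$ is covered before time $t_{m+1}$ by a chain which starts in $B(y_m,a(2AD_m))$ after time $t_m$ and stays within $O(D_m^{1-\gamma})$ of the piece. Choose these chains from the last to the first, so that each one covers the first germ of the next one, and concatenate them.
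\end{proof}

Put $\bar v_i:=\limsup_{t\to\infty}t^{-1}\sup\{|z|:z\in S^i_t\}$. By Lemma \ref{lem:disp}, a.s.\ $\bar v_i\le v_i$. The next lemma is a version of the spiral argument of \cite{HP2}.

\begin{lem}
\label{lem:spiral}
Almost surely on $\Coex$, we have $\bar v_1=\bar v_2\le1$.
\end{lem}

\begin{proof}
Let $L$ be such that the origin is $L$-regular. Suppose that $\bar v_i<u<u'<u''<\bar v_j$. We show that type $i$ is bounded. For large $s$ we have $S^i_s\subset B(0,us)$. Take $t_0$ large and $z\in S^j_{t_0}$ with $|z|\ge u''t_0$. For a large $A$ independent of $t_0$, the lineage of $z$ is located in $Q(0,A|z|)$. By (R1) and (R3), it contains a grain with radius at least $a(A|z|)$ whose germ $y_0$ is within distance $2(A|z|)^{1-\gamma}$ of $z$. In particular, $|y_0|\ge u't_0$ and $B(y_0,a(2A|y_0|))$ is infected at time $t_0$.

Choose $\phi\in(0,\pi/3]$ with $v_j\cos\phi\ge u'$. Consider the outward routes from $y_0$ whose angles are at most $\phi$. A full piece with angle $\phi'$ turns the direction of the current point by $\phi'/2$. So any direction is reached after $N:=\lceil2\pi/\phi\rceil$ pieces, and any $y$ with $|y|\ge2^N|y_0|$ is the end of such a route. Travelled at speed $v_j$ from time $t_0$, these routes stay in $\{(y,t):|y|\ge u't\}$. For large $t_0$, the grains of the chains given by Lemma \ref{lem:route} therefore avoid type $i$. By \eqref{eq:effective}, every such $y$ gets type $j$.
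\end{proof}

We shall also use straight routes.

\begin{lem}
\label{lem:ray}
Let $L$ be large and let $e$ be a unit vector. Assume that the origin is $L$-regular and that $B(0,b/2)\subset S^j_0$. Then either $\bar v_j=v_j$, or there are $\lambda\ge0$, $s\ge0$ and $c\in S^{3-j}_s$ with
\begin{equation}
\label{eq:obstacle}
\|(c,s)-(\lambda e,\lambda/v_j)\|\le C(L+\lambda)^{1-\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:route} to the routes $0,Le,2Le,\dots,2^nLe$, $n\ge1$. If the second case fails, all these chains are effective by \eqref{eq:effective}.
\end{proof}

\subsection{Coexistence allows finitely many almost looping times (Step 2)}

\begin{defin}
\label{def:alt}
Let $K\ge1$. A time $n\ge0$ is \textbf{$K$-almost looping} if there are $x\in\R^d$, a unit vector $e$ and a chain of $\X^2$ with times in $(n,n+K]$ such that:
\begin{itemize}
\item[$(i)$] the first germ is in $S^2_n$, all the germs are in $B(x,K)\setminus S^1_n$, and the last grain is $B(x,R)$ with $R\ge a_0$;
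\item[$(ii)$] $\sca{z-x}e\le\eta|z-x|-1$ for every $z\in S^1_n$.
\end{itemize}
\end{defin}

\begin{prop}
\label{pr:finite}
For every $K$, a.s.\ on $\Coex$, only finitely many integers are $K$-almost looping.
\end{prop}

Let us first describe the local modification. Let $L$ be large. A configuration of outbursts in a bounded time window is \emph{frozen around $x$} if, for each of its chains and each point $z$ covered by this chain,
$$|z-x|\ge3L\qquad\text{and}\qquad|z-c_1|\le\eps|z-x|.$$
A \emph{bridge} from $x$ in direction $e$ is a chain with radii in $[b,b']$ whose germs lie within distance $a_0/2$ of the points $x+(2Lj/N)e$, $0\le j\le N:=\lceil8L/b\rceil$. Its grains lie in $B(x,3L)$, and the last one contains $B(x+2Le,b/2)$.

\begin{lem}
\label{lem:modif}
Fix $L$, $i$ and a time window of positive finite length. With positive probability, $\X^i$ is frozen around $x$ in this window. With positive probability, it consists of a bridge and of a configuration frozen around $x$. These probabilities do not depend on $x$ or $e$.
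\end{lem}

\begin{proof}
By Lemma \ref{lem:disp}, the first germs of the chains which violate the definition of a frozen configuration a.s.\ form a bounded set. So, for some deterministic $L_1\ge3L$, the outbursts with germs outside $B(x,L_1)$ form a frozen configuration with positive probability. Independently, those with germs in $B(x,L_1)$ are absent with positive probability, and form exactly a bridge with positive probability.
\end{proof}

\begin{lem}
\label{lem:win}
Let $L$ be large. If $B(0,b/2)\subset S^2_0$ and $S^1_0\subset\{z:\sca ze\le3\eta|z|-L\}$, then $\PP(\Coex)\le1/2$.
\end{lem}

\begin{proof}
With probability at least $1/2$, the origin is $L$-regular. Suppose then that \eqref{eq:obstacle} holds with $j=2$. By Lemma \ref{lem:disp}, the ancestor $z\in S^1_0$ of $c$ satisfies $|z-\lambda e|\le\lambda/v+C(L+\lambda)^{1-\gamma}$. The function $\sca\cdot e-3\eta|\cdot|$ is $(1+3\eta)$-Lipschitz, so
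$$(1-3\eta)\lambda+L\le(1+3\eta)\lambda/v+C(L+\lambda)^{1-\gamma}.$$
By \eqref{eq:eta}, this is impossible for large $L$. Hence $\bar v_2=v>1$, and Lemma \ref{lem:spiral} excludes coexistence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:finite}]
Let $\mathcal G_n$ be generated by $\X^1$ up to time $n$ and by $\X^2$ up to time $n+K$. The event that $n$ is $K$-almost looping belongs to $\mathcal G_n$. On this event, choose $x$, $e$ and the chain measurably. Fix a large $L\ge K$. With conditional probability bounded below, $\X^1$ is frozen around $x$ during $(n,n+K+1]$, and $\X^2$ contains a bridge from $x$ in direction $e$ during $(n+K,n+K+1]$.

In that case the slow set does not change inside $B(x,3L)$. By \eqref{eq:effective} and $(i)$, the chain of Definition \ref{def:alt} is effective. By $(ii)$, so is the bridge, and $B(x',b/2)$ is fast at time $n+K+1$, where $x':=x+2Le$. A point $z$ which is slow at this time is within distance $\eps|z-x|$ of $S^1_n$. By $(ii)$ we get $\sca{z-x}e\le3\eta|z-x|$, and then
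$$\sca{z-x'}e\le3\eta|z-x'|-2L(1-3\eta)\le3\eta|z-x'|-L.$$
We restart the process and apply Lemma \ref{lem:win}. Thus $\PP(\Coex\,|\,\mathcal G_n)$ is bounded away from $1$ at almost looping times, uniformly in $n$. By L\'evy's zero-one law, it tends to $1$ a.s.\ on $\Coex$.
\end{proof}

\subsection{A record in the non-polluted region (Step 3)}

Steps 3 and 4 prove the following deterministic statement.

\begin{prop}
\label{pr:alp}
There is $K$, and for each $m$ there is $D_*$, with the following property. Assume that the origin is $m$-clean. Let $D\ge D_*$ and let $e$ be a unit vector such that:
\begin{itemize}
\item[\rm(H1)] $\sca ze\le\eps(D+|z|)$ for all $z\in S^1_0\cup S^2_0$;
\item[\rm(H2)] $\|(z,s)-(De,D)\|\le\eps D$ for some $s$ and some $z\in S^2_s$.
\end{itemize}
Then the set of $K$-almost looping times contains a closed interval of length $1$.
\end{prop}

Let $\mathcal F:=\{(z,s):s\ge0,\ z\in\overline{S^2_s}\}$. A point $p\in\mathcal F$ is a \emph{record} of a function $\psi$ if $\psi(q)\le\psi(p)$ for all $q\in\mathcal F$ whose time is at most that of $p$. To avoid the pollution, we perturb $\psi$ by small cones, in the manner of Ekeland's variational principle \cite{E}.

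\begin{lem}
\label{lem:record}
Under the assumptions of Proposition \ref{pr:alp}, there is an $r_0$-regular point $p=(x,t)\in\mathcal F$ with $t\ge\eps D/(4v)$ such that:
\begin{itemize}
\item[$(a)$] some effective outburst $(c,t,R)\in\X^2$ satisfies $|c-x|\le r_0$ and $R\ge a_0$;
\item[$(b)$] with $g(z,s):=\sca{z-x}e+t-s$, the inequality
\begin{equation}
\label{eq:cone}
g(q)\le9\eps\|q-p\|
\end{equation}
holds for all $q\in\mathcal F$ with time at most $t$, and for all $q\in S^1_0\times\{0\}$.
\end{itemize}
\end{lem}

\begin{proof}
We start with a remark. Let $\psi$ be $2$-Lipschitz and strictly decreasing in time. Let $h$ be a level which $\psi$ reaches or exceeds on $\mathcal F$, but not at time $0$. Let $t'$ be the first time at which it does so, and let $p'=(x',t')\in\mathcal F$ maximize $\psi$ at that time. We call $p'$ the \emph{first passage} of $\psi$ above $h$. It is a record. Moreover, $x'$ lies in the closed grain of an effective fast outburst with time $t'$, whose germ $c'$ was already fast. Hence
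\begin{equation}
\label{eq:overshoot}
h\le\psi(p')\le h+2|x'-c'|.
\end{equation}

\smallskip\noindent\textbf{The top scale.} Put $\psi(z,s):=\sca ze-(1-8\eps)s-2\eps|z|$. By (H1), $\psi(z,0)\le\eps D-\eps|z|$ on both initial sets. Since $\psi(De,D)=6\eps D$, we have $\psi\ge4\eps D$ at the point given by (H2). Let $p^*=(x^*,t^*)$ be the first passage of $\psi$ above $3\eps D$. Then $t^*\le2D$. By Lemma \ref{lem:disp}, some $z\in S^2_0$ satisfies $|x^*-z|\le2vD+C(D+|x^*|)^{1-\gamma}$. Besides, $0\le\psi(p^*)\le\eps D-\eps|z|+2|x^*-z|$. For large $D$, these two inequalities give $\|p^*\|\le C_3D$, where $C_3$ may depend on $\eps$.

Let $J$ satisfy $r_{J+1}\le C_3D<r_{J+2}$. For large $D$, we have $J\ge m$ and $100\,r_J\le\eps D$. By cleanness, $p^*$ is not $k$-polluted for any $k\ge J$. Set $p_k:=p^*$ for $k\ge J$, and $\psi_J:=\psi$.

\smallskip\noindent\textbf{The descent.} For $k=J,\dots,1$, we set
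$$\psi_{k-1}:=\psi_k-\delta_k\|\cdot-p_k\|$$
and we construct a record $p_{k-1}$ of $\psi_{k-1}$. It will not be $(k-1)$-polluted, and it will satisfy
\begin{equation}
\label{eq:descent}
\|p_{k-1}-p_k\|\le r_k/2,\qquad\psi_{k-1}(p_{k-1})\ge\psi_k(p_k)-50\,r_{k-1}.
\end{equation}
All the $\psi_k$ are $2$-Lipschitz and strictly decreasing in time. Once $p_k$ is constructed, $Q(p_k,r_j)\subset Q(p_j,3r_j)$ for every $j\ge k$, so $p_k$ is $r_k$-regular.

The point $p_k$ is itself a record of $\psi_{k-1}$, and it is our first candidate. The second one is the first passage $p'=(x',t')$ of $\psi_{k-1}$ above $h:=\psi_k(p_k)-50\,r_{k-1}$. It is well defined, because $h\ge2\eps D$ while $\psi_{k-1}\le\eps D$ on the initial sets. It does not come later than $p_k$, so
$$h\le\psi_{k-1}(p')\le\psi_k(p_k)-\delta_k\|p'-p_k\|.$$
This gives $\|p'-p_k\|\le r_k/2$. Lemma \ref{lem:disp} at $p_k$ yields $|x'-c'|\le Cr_k^{1-\gamma}\le r_{k-1}$, since $(1+\kappa)(1-\gamma)<1$. By \eqref{eq:overshoot},
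$$\psi_{k-1}(p')\le\psi_{k-1}(p_k)-48\,r_{k-1},$$
and so $\|p'-p_k\|\ge24\,r_{k-1}$. As $p_k$ is not $k$-polluted, one of the two candidates is not $(k-1)$-polluted. We take it as $p_{k-1}$.

\smallskip\noindent\textbf{The bottom scale.} Let $p=(x,t):=p_0$. It is $r_0$-regular. Like all the $p_k$, it lies in the closed grain of an effective fast outburst with the same time. By Lemma \ref{lem:disp}, the germ is within distance $r_0$ of $x$. Since $p$ is not $0$-polluted, $(a)$ follows.

By \eqref{eq:descent}, $\psi_0(p)\ge2\eps D$. So $\psi_0(q)\le\psi_0(p)$ for all the points $q$ listed in $(b)$. The function $\psi_0-g$ is $9\eps$-Lipschitz and $g(p)=0$, which proves \eqref{eq:cone}. Finally, $\psi(x,0)\ge2\eps D$ implies $\mathrm{dist}(x,S^2_0)\ge\eps D/2$. Lemma \ref{lem:disp} then gives $t\ge\eps D/(4v)$ for large $D$.
\end{proof}

\subsection{The record is shielded from the slow type (Step 4)}

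Let $p=(x,t)$ be given by Lemma \ref{lem:record}. A \emph{slow point} is a point $q=(x+w,t-u)$ with $0\le u\le t$ and $x+w\in S^1_{t-u}$. In these coordinates,
$$g(q)=\sca we+u,\qquad\|q-p\|=|w|+u.$$
Below, $U\ge6r_0$ is a large constant. It does not depend on $m$ or $D$. We first show that slow points lying well inside the cone free of fast points cannot reach $x$ much before time $t$.

\begin{lem}
\label{lem:A}
Every slow point with $u\ge U$ and $g(q)\ge10\eps\|q-p\|$ satisfies $|w|\ge u-u^{1-\gamma/2}$.
\end{lem}

\begin{proof}
The function $\Gamma(q):=g(q)-9\eps\|q-p\|$ is concave, $2$-Lipschitz and decreasing in time. By \eqref{eq:cone}, the set $\{\Gamma>0\}$ contains no point of $\mathcal F$ up to time $t$, and no initial slow point.

Assume that there are counterexamples. Choose one, $q=(z,s)$, whose value of $u$ exceeds half of the supremum of these values. Then $\Gamma(q)\ge\eps u$. Put $\ell:=(5u)^{1-\gamma}$ and $a:=a(5u)$. By Lemma \ref{lem:disp}, the part of the lineage of $z$ with times in $(s-u,s]$ is located in $Q(p,5u)$.

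Suppose that this part has no radius larger than or equal to $a$. By (R3), the ancestor $z'$ of $z$ at time $\max(s-u,0)$ is within distance $\ell$ of $z$. If $s\le u$, then $\Gamma(z',0)\ge\eps u-2\ell>0$, which is excluded. If $s>u$, then $(z',s-u)$ is a counterexample with $2u$ in place of $u$, which is excluded too.

So there is a last grain with radius at least $a$ in this part. By (R1) and (R3), its germ $c$ is within distance $2\ell$ of $z$. The ball $B(c,a)$ is infected at time $s$. By (R2), a chain of $\X^1$ starts in this ball after time $s$, covers $x$, and is located within distance $\ell$ of the segment from $(c,s)$ to $(x,s')$, where $s':=s+|c-x|$. At the ends of this segment,
$$\Gamma(c,s)\ge\eps u-4\ell,\qquad \Gamma(x,s')=(1-9\eps)(t-s')\ge(1-9\eps)(u^{1-\gamma/2}-2\ell).$$
For large $U$ both values exceed $2\ell$, and $s'+\ell<t$. By concavity, $\Gamma>0$ at all the locations of the chain. So the chain is effective, by \eqref{eq:effective}. At time $s'+\ell$, a neighbourhood of $x$ is therefore infected. Since $\Gamma(x,s'+\ell)>0$, a possibly smaller neighbourhood is entirely slow. This contradicts $p\in\mathcal F$.
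\end{proof}

The next lemma is our shield. Its proof shows that a slow lineage in the cone is almost straight, in the spirit of Newman \cite{N}, and so cannot leave the cone when it is followed back to time $0$.

\begin{lem}
\label{lem:B}
Every slow point with $u\ge U$ satisfies $g(q)\le\eta\|q-p\|$.
\end{lem}

\begin{proof}
Assume that $g(q)>\eta\Delta$, where $\Delta:=\|q-p\|\ge U$. Put
$$M:=(40/\eta)^2,\qquad T_j:=2^jM\Delta,\qquad E_j:=T_j^{1-\gamma/2},\qquad u_j:=\min(T_j,t).$$
Let $N\ge0$ be the first index with $u_N=t$. For $0\le j\le N$, let $q_j=(x+w_j,t-u_j)$ be given by the ancestor of $q$ at time $t-u_j$. Put also $q_{-1}:=q$. For large $U$, Lemma \ref{lem:disp} gives $|w_j-w_i|\le u_j-u_i+E_j$ whenever $-1\le i<j$. Hence
\begin{equation}
\label{eq:anc}
g(q_j)\ge g(q_i)-E_j,\qquad|w_j|\le u_j+\Delta+E_j,\qquad\|q_j-p\|\le3T_j.
\end{equation}
We prove by induction that $g(q_j)\ge30\eps T_j$ for $0\le j\le N$. This contradicts \eqref{eq:cone} for $j=N$, since $q_N$ is an initial slow point.

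For large $U$ we have $E_0\le\eta\Delta/4$. So $g(q_0)\ge\eta\Delta/2\ge30\eps T_0$, by \eqref{eq:eta}.

Assume the claim up to some $j<N$. For $0\le i\le j$ we have $u_i=T_i$, and Lemma \ref{lem:A} gives $|w_i|\ge T_i-E_i$. With $n_i:=w_i/|w_i|$, it follows that
\begin{equation}
\label{eq:scalar}
\sca{n_i}{w_{i-1}}\ge|w_i|-|w_i-w_{i-1}|\ge u_{i-1}-2E_i.
\end{equation}
For $i=0$, this reads $\sca{n_0+e}w\ge g(q)-2E_0\ge\eta\Delta/2$. So $|n_0+e|\ge\eta/2$. For $i\ge1$, \eqref{eq:anc} and \eqref{eq:scalar} give
$$|n_i-n_{i-1}|^2=2-2\sca{n_i}{n_{i-1}}\le\frac{2(\Delta+3E_i)}{T_{i-1}}.$$
Summing the square roots, we obtain for large $U$
$$|n_j-n_0|\le5M^{-1/2}+CU^{-\gamma/4}\le\eta/4.$$
Thus $|n_j+e|\ge\eta/4$, that is, $\sca{n_j}e\ge-1+\eta^2/32$. By \eqref{eq:anc},
$$g(q_j)\ge T_j-\Big(1-\frac{\eta^2}{32}\Big)(T_j+\Delta+E_j)\ge\frac{\eta^2}{32}T_j-\Delta-E_j\ge\frac{\eta^2}{40}T_j.$$
Finally, $g(q_{j+1})\ge g(q_j)-E_{j+1}\ge\eta^2T_{j+1}/100\ge30\eps T_{j+1}$.
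\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:alp}]
For large $D_*$ we have $t\ge U+1$. Let $n\in[t-U-1,t-U]$, and let $(c,t,R)$ be the outburst of Lemma \ref{lem:record} $(a)$. We check Definition \ref{def:alt} with $c$ in place of $x$. By Lemma \ref{lem:B}, every $z\in S^1_n$ satisfies $\sca{z-x}e\le\eta|z-x|-U/2$. Since $|c-x|\le r_0$ and $U\ge6r_0$, Item $(ii)$ follows.

Consider the part of the lineage of $c$ after time $n$, followed by $(c,t,R)$. This chain starts in $S^2_n$. Its germs all become fast, so none is in $S^1_n$. By Lemma \ref{lem:disp} at $p$, they lie within distance $CU$ of $c$. So Item $(i)$ holds with $K:=(C+2)U$.
\end{proof}

\subsection{Conclusion}

Let $\rho(s):=\sup\{|z|:z\in S^1_s\cup S^2_s\}$. A time is \emph{leading} if an effective outburst with radius at least $b$ increases $\rho$ by at least $3b/4$ at that time.

\begin{lem}
Almost surely there are infinitely many leading times $\tau_1<\tau_2<\cdots$.
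\end{lem}

\begin{proof}
Let $V_s$ be the volume of the layer of infected points $z$ with $|z|>\rho(s)-b/4$. It is positive because the infected set is open, and it does not decrease while $\rho$ is constant. Effective outbursts with germ in this layer occur at rate at most $CV_s$. Those with radius at least $b$ occur at rate at least $c_*V_s$, and they give leading times. A counting process has a.s.\ finitely many jumps exactly when the integral of its rate is finite. So it suffices to show that $\int_0^\infty V_s\,ds=\infty$ a.s.

If the integral is finite, only finitely many effective outbursts come from the layer. After the last one, any outburst which increases $\rho$ has radius at least $b/4$, and so leaves a ball of radius $b/8$ in the new layer. Then $V_s$ is eventually bounded away from $0$, a contradiction.
\end{proof}

Let $K$ be given by Proposition \ref{pr:alp}. Fix $m$ such that the origin is $m$-clean with probability at least $1/2$. Then fix $L\ge r_m$ large. Let $\mathcal B_N$ be the event that $\Coex$ holds and that no integer $n\ge N$ is $K$-almost looping. We claim that, for some $\delta>0$ and all $k$ and $N$,
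\begin{equation}
\label{eq:final}
\PP(\mathcal B_N\,|\,\text{the past at time }\tau_k)\le1-\delta\qquad\text{on }\{\tau_k\ge N\}.
\end{equation}
Since $\tau_k\to\infty$, L\'evy's zero-one law then gives $\PP(\mathcal B_N)=0$. By Proposition \ref{pr:finite}, Theorem \ref{th:main} follows.

It remains to prove \eqref{eq:final}. Let $(c,\tau_k,R)\in\X^j$ be the leading outburst. Put $e:=c/|c|$ and $x:=(\rho(\tau_k)-b/4)e$. At time $\tau_k$, the ball $B(x,b/4)$ has type $j$. All the infected points satisfy $\sca{z-x}e\le b/4$, and those of the other type satisfy $\sca{z-x}e\le-b/2$.

By Lemma \ref{lem:modif}, with conditional probability bounded below, the following happens during $(\tau_k,\tau_k+1]$. The process $\X^{3-j}$ is frozen around $x$, and $\X^j$ consists of a bridge from $x$ in direction $e$ and of a frozen configuration. The bridge is then effective. No chain mixes it with the other outbursts, whose grains avoid $B(x,3L)$. Restart the process at time $\tau_k+1$, with $x+2Le$ as the new origin. The new initial sets satisfy
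\begin{equation}
\label{eq:launch}
B(0,b/2)\subset S^j_0\subset\{\sca ze\le\eps|z|+2b'\},\qquad S^{3-j}_0\subset\{\sca ze\le\eps|z|-L\}.
\end{equation}
If $j=2$, Lemma \ref{lem:win} shows that coexistence fails with probability at least $1/2$.

Let $j=1$. With probability at least $1/2$, the new origin is $m$-clean. We show that, a.s.\ on this event, coexistence implies (H1) and (H2) for some $D\ge D_*$ and some direction. Proposition \ref{pr:alp} then provides an almost looping integer time after $\tau_k$, which excludes $\mathcal B_N$. Lemma \ref{lem:ray} leaves two cases.
\begin{itemize}
\item \emph{The fast type blocks the ray.} Then \eqref{eq:obstacle} holds for some $c\in S^2_s$. By \eqref{eq:launch}, the ancestor of $c$ at time $0$ has norm at least $L/2$. Lemma \ref{lem:disp} gives $L/2\le(v+1)\lambda+C(L+\lambda)^{1-\gamma}$. So $\lambda\ge L/(4v+4)$ for large $L$. Then (H1) and (H2) hold with $D=\lambda$ and the direction $e$.
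\item \emph{The slow type has $\bar v_1=1$.} On $\Coex$, Lemma \ref{lem:spiral} gives $\bar v_2=1$. So there are arbitrarily large $D$ and $z\in S^2_D$ with $\big||z|-D\big|\le\eps D$. This is (H2) in the direction $z/|z|$. Condition (H1) holds for large $D$, because the initial sets are bounded.
\end{itemize}
This proves \eqref{eq:final} and Theorem \ref{th:main}. \qed

\end{document}
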